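\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\def\A{\mathbb{A}}\def\C{\mathbb{C}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}
\def\Oo{\mathcal{O}}\def\Pp{\mathcal{P}}\def\Dd{\mathcal{D}}
\def\GL{\mathrm{GL}}\def\Sp{\mathrm{Sp}}\def\Ad{\mathrm{Ad}}\def\Nrd{\mathrm{Nrd}}
\def\trd{\mathrm{trd}}\def\Speh{\mathrm{Speh}}\def\diag{\mathrm{diag}}
\def\vol{\mathrm{vol}}\def\sgn{\mathrm{sgn}}\def\bx{\mathbf{x}}\def\dm{d^\times\!}
\renewcommand{\Re}{\mathrm{Re}}

\title[Symplectic periods of cusp forms]{An exact formula for the symplectic
periods of cusp forms on quaternionic $\GL_n(B)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a quaternion division algebra $B$ over a number field, we compute the
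symplectic periods of the cusp forms on $\GL_n(B)$. When the
Jacquet--Langlands transfer is the Speh representation attached to a cuspidal
representation $\tau$ of $\GL_n$, the square of the period is
$L(2,\tau,\Ad)/L(1,\tau,\Ad)$ times zeta values and local factors. This is the
Euler product predicted by Sakellaridis and Venkatesh, the local factors being
normalised here by a Schur orthogonality relation. For definite $B$ over $\Q$,
it gives the exact size of the average of a Hecke--Maass form with regular
parameter over a genus of hermitian lattices.
\end{abstract}

\maketitle

\noindent 2010 Mathematics Subject Classification: 11F67, 11F70, 22E50

\noindent Keywords and Phrases: Intertwining periods, Jacquet--Langlands
correspondence, Quaternion hermitian forms, Special values of $L$-functions,
Symplectic periods

\section{Introduction}

\subsection{}
Let $k$ be a number field with ring of ad\`eles $\A$, let $B$ be a quaternion
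division algebra over $k$, and let $n\ge2$. The group $G=\GL_n(B)$ acts on the
space $V$ of hermitian matrices by $x[g]=g^*xg$. Let $X\subset V$ be the set of
invertible ones. The stabiliser $H_\xi$ of a point $\xi\in X(k)$ is an inner
form of $\Sp_{2n}$. The \emph{symplectic periods} of a cusp form $\varphi$ on
$G(\A)$ make up a function on $X(\A)$:
\begin{equation}\label{defP}
P_\varphi(\xi[g])=\int_{H_\xi(k)\backslash H_\xi(\A)}\varphi(hg)\,dh,
\qquad \xi\in X(k),\ g\in G(\A).
\end{equation}
Both this integral and the Petersson product $\langle\ ,\ \rangle$ on
$G(k)\backslash G(\A)^1$ are taken with respect to probability measures.

For the split pair $(\GL_{2n},\Sp_{2n})$, Jacquet--Rallis \cite{JR} showed that
the period vanishes on cusp forms, but not on the residual representation
$\Speh(\tau,2)$ attached to a cuspidal representation $\tau$ of $\GL_n(\A)$.
Offen \cite{Of} expressed the periods of residual forms in terms of
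Rankin--Selberg $L$-values, by writing these forms as residues of Eisenstein
series. Verma \cite{Ve} found that cusp forms on $G(\A)$ can have non-zero
periods. This forces the Jacquet--Langlands transfer of the representation
$\Pi$ that they generate to be non-cuspidal, hence of the form
\begin{equation}\label{JL}
\mathrm{JL}(\Pi)=\Speh(\tau,2).
\end{equation}
For odd $n$, every $\tau$ arises from a cuspidal $\Pi$ in this way. These forms
are not residues, and the problem is to find the value of their periods. For
$n=2$ the pair is isogenous to $(\mathrm{SO}_6,\mathrm{SO}_5)$ and the theta
correspondence applies (see \cite{GW}). We know of no earlier formula for
general $n$.

\subsection{}\label{SVpred}
The answer is predicted by the global conjecture of Sakellaridis--Venkatesh
(\cite{SV} \S17.4), once it is transposed to inner forms. The quotient
$|P_\varphi(x)|^2/\langle\varphi,\varphi\rangle$ should be a rational multiple
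of a regularised product of local hermitian forms, the form at $v$ being
normalised by the Plancherel measure of $\GL_n(k_v)$. When $\tau_v$ is
square-integrable, this normalisation is a Schur orthogonality relation on
$X(k_v)$ whose constant is the formal degree of $\tau_v$, that is, an adjoint
$\gamma$-factor \cite{HII}. We show that such a relation holds, in a limiting
form, for every local component of $\Pi$, tempered or not. We then prove the
formula with the resulting local factors. The rational constant is $1$.

Throughout, we treat $k_\infty=k\otimes\R$ as a single place $\infty$, and we
fix a non-trivial character $\psi$ of $\A/k$. Given a $G(k_v)$-map
$\ell_v:\Pi_v\to C^\infty(X(k_v))$, set
\[
Z_v(s,\Phi,\varphi,\varphi')=\int_{X(k_v)}\Phi(x)\,\ell_v(\varphi)(x)\,
\overline{\ell_v(\varphi')(x)}\,|\det x|^s\,\dm x
\]
for $\Phi\in C_c^\infty(V(k_v))$ and $\varphi,\varphi'\in\Pi_v$ (see Section
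\ref{S2} for $\det$ and the measures).

\begin{theo}\label{MAIN1}
Let $\Pi$ be a unitary cuspidal representation of $G(\A)$ satisfying \eqref{JL}.
\begin{enumerate}
\item The map $\varphi\mapsto P_\varphi$ is a tensor product of non-zero maps
$\ell_v$. For each $v$, the integral $Z_v$ extends meromorphically to $\C$, and
there is a $\kappa_v\in\C^\times$ such that
\begin{equation}\label{schur}
\lim_{s\to0}\gamma(s,\tau_v\times\tau_v^\vee,\psi_v)\,Z_v(s,\Phi,\varphi,\varphi')
=\kappa_v\,\Phi(0)\,\langle\varphi,\varphi'\rangle_v .
\end{equation}
In particular, the quantity
$\alpha_v(\varphi,x)=|\ell_v(\varphi)(x)|^2/(|\kappa_v|\langle\varphi,\varphi\rangle_v)$
does not depend on the scaling of $\ell_v$ or of the invariant inner product
$\langle\ ,\ \rangle_v$.
\item Let $\varphi=\otimes\varphi_v\in\Pi$ be non-zero and let $x\in X(\A)$. Let
$S$ be a finite set of places containing $\infty$, outside which $B$ is split,
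$\psi$ is unramified, $\varphi_v$ is spherical and $x_v\in X(\Oo_v)$. Then
\begin{equation}\label{mainformula}
\frac{|P_\varphi(x)|^2}{\langle\varphi,\varphi\rangle}
=\prod_{i=2}^n\frac{\zeta_k^S(2i-1)}{\zeta_k^S(2i)}\cdot
\frac{L^S(2,\tau,\Ad)}{L^S(1,\tau,\Ad)}\cdot\prod_{v\in S}\alpha_v(\varphi_v,x_v).
\end{equation}
\end{enumerate}
\end{theo}

By local multiplicity one, $\alpha_v$ depends only on $\Pi_v$ if $v$ is finite,
or if $v=\infty$ and $B\otimes\R$ is split. Multiplicity one fails over
Hamilton's quaternions, so there one must also find which map $\ell_\infty$
occurs. Our second theorem does this for principal series, and computes
$\kappa_v$. The induced representation $I(\chi)$, its pairing $(\ ,\ )$ with
$I(\chi^{-1})$ and the Poisson transform $\Pp_\chi$ are defined in
\S\ref{local} and \S\ref{poisson}.

\begin{theo}\label{MAIN2}
Let $v$ be a place where $B$ is ramified, which is either finite or the real
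place of $k=\Q$. Suppose that $\tau_v=\chi_1\times\dots\times\chi_n$ for
characters $\chi_i$ of $k_v^\times$. If $v$ is real, suppose that their
restrictions to $\R_{>0}$ are distinct. Then $\Pi_v\simeq I(\chi)$, the map
$\ell_v$ is a multiple of $\Pp_\chi$, and
\[
\alpha_v(f,x)=\Big|\prod_{i\ne j}\gamma(-1,\chi_i/\chi_j,\psi_v)\cdot
\frac{\Pp_\chi f(x)\,\Pp_{\chi^{-1}}f^\vee(x)}{(f,f^\vee)}\Big|,
\]
where $f^\vee\in I(\chi^{-1})$ is defined by
$(\,\cdot\,,f^\vee)=\langle\,\cdot\,,f\rangle_v$.
\end{theo}

\subsection{}
Suppose that $k=\Q$, that $B$ is definite and that $\psi$ is the standard
character. If $\varphi$ is spherical at every place and $x_\infty=1$, then
$P_\varphi(x)$ is the weighted average of finitely many values of $\varphi$,
indexed by the classes in a genus of positive definite hermitian lattices. Let
$S$ be the set of places where $B$ is ramified, and
$\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$.

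\begin{coro}\label{MAIN3}
Let $\tau$ be an everywhere spherical cuspidal representation of
$\mathrm{PGL}_n(\A)$, with
$\tau_\infty=|\cdot|^{\lambda_1}\times\dots\times|\cdot|^{\lambda_n}$ and
distinct $\lambda_i$. Then $\Speh(\tau,2)$ is the transfer of an everywhere
spherical cuspidal representation of $G(\A)$. Let $\varphi$ be a spherical
vector of norm $1$ in it.
\begin{enumerate}
\item If $x_\infty=1$, the Archimedean factor in \eqref{mainformula} is
\[
\alpha_\infty=\prod_{i<j}\frac{2\pi^2}{(j-i)(2j-2i+1)}\cdot\prod_{i\ne j}
\Big|\frac{\Gamma_\R(\lambda_i-\lambda_j+2)}{\Gamma_\R(\lambda_i-\lambda_j-1)}\Big|.
\]
\item There is a finite set $\Sigma\subset G(\A)$, depending only on $n$ and
$B$, such that
\[
\max_{g\in\Sigma}|\varphi(g)|\gg_{n,B,\varepsilon}
\prod_{i<j}|\lambda_i-\lambda_j|^{3/2-\varepsilon}
\]
for every such $\tau$ with $|\lambda_i-\lambda_j|\ge1$ for all $i\neq j$.
\end{enumerate}
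\end{coro}

This is the quaternionic counterpart of the formula of Lapid--Offen \cite{LO1}
for compact unitary periods. The local upper bound for $|\varphi(g)|$ has
exponent $2$ in place of $3/2$. Lower bounds obtained by averaging, as in
\cite{BM}, produce some large forms in a family, whereas (2) applies to each
form.

\subsection{}
The proof of Theorem \ref{MAIN1} takes place on $\GL_{2n}(B)$. We integrate a
truncated Eisenstein series, induced from $\Pi\otimes\Pi$, against a sum over
the hermitian matrices of size $2n$. The open parabolic orbits give an
intertwining period $J(z)$ in the sense of \cite{JLR}, which involves the
product of two symplectic periods. The closed orbit gives the Petersson product
and a pole at $z=1$. Because of \eqref{JL}, the Eisenstein series has no pole at
this point. So the residue of $J(z)$ must cancel the closed orbit (Section
\ref{S4}).

Doubling the rank in order to study a period of the inducing data is the method
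of Matringe--Offen--Yang \cite{MOY}. They obtain non-vanishing criteria for
linear, twisted linear and Galois periods when the transfer is cuspidal; in
their setting the roles of the open and closed orbits are exchanged. For
unitary periods on $\GL_n$, open and closed periods are compared in \cite{FLO},
and the formula of Sakellaridis--Venkatesh is in \cite{BP}. The intertwining
period $J(z)$ for our pair is studied by
Matringe--S\'echerre--Stevens--Suzuki \cite{MSSS}, who compute its unramified
factors. Like them, and like Matringe \cite{Mat}, we control the remaining local
factors by a global identity.

\subsection{}
Two more steps turn this residue into an exact formula (Section \ref{S5}).
First, on a slice transverse to the closed orbit, the local factor of $J(z)$ is
precisely $Z_v(z-1)$. Secondly, we twist one copy of $\Pi$ by a Hecke character
which is trivial at $v$ and in general position at the other bad places. This
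removes the closed orbit, and shows that the pole of $Z_v$ is cancelled by the
zero of the $\gamma$-factor. No description of $\Pi_v$ is needed.

For Theorem \ref{MAIN2}, we compute $\kappa_v$ as a multiple residue by
reduction to rank one (Section \ref{S6}). We then single out $\ell_\infty$ in a
space of dimension $2^n$ by Poisson summation on $V$ (Section \ref{S7}).

\subsection{}
We do not prove a Plancherel formula for $L^2(X(k_v))$, and hence do not
identify $\alpha_v$ with a Plancherel density for all tempered $\tau_v$. In
Section \ref{S8} we make this comparison in the unramified, square-integrable
and definite cases. For split $B_v$ and finite $v$, the Plancherel formula is
due to Lapid--Offen \cite{LO2}.

\section{Hermitian matrices and periods}\label{S2}

\subsection{}
Let $D$ be a quaternion algebra over a field $F$ of characteristic $0$. Put
$G_N=\GL_N(D)$, write $g^*$ for the conjugate transpose of $g$, and set
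$\theta(g)=(g^*)^{-1}$. Let $V_N$ be the space of hermitian matrices of size $N$
and $X_N=V_N\cap G_N$. Moore's determinant $\det$ is the polynomial of degree
$N$ on $V_N$ such that $\det1=1$ and $\det x[g]=\Nrd(g)\det x$. If $D$ is split,
$V_N$ is the space of alternating matrices of size $2N$ and $\det$ is the
Pfaffian. We omit the index when $N=n$.

Let $Q=MU_Q$ be the upper triangular parabolic subgroup of $G_{2n}$ with
$M=G\times G$. We write
\[
\bx=\begin{pmatrix}x&b\\b^*&y\end{pmatrix}\in X_{2n},\qquad
x'=y-b^*x^{-1}b,\qquad \iota(x)=\begin{pmatrix}x&1\\1&0\end{pmatrix}.
\]
If $x$ is invertible, then $\bx=\diag(x,x')[u]$ for a unique $u\in U_Q$. An
element of $Q$ with diagonal blocks $g_1,g_2$ changes $(x,x')$ into
$(x[g_1],x'[g_2])$. The map $V\times Q\to X_{2n}$ given by
$(x,p)\mapsto\iota(x)[p]$ is a submersion.

\subsection{}\label{local}
Suppose that $F$ is local, with a non-trivial character $\psi$. Write $\nu$ for
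both $|\cdot|$ and $|\Nrd|$. We give $F$ and $D$ the measures which are
self-dual for $\psi(tt')$ and $\psi(\trd(b\bar b'))$, and spaces of matrices the
product measures. Then $dx$ is self-dual on $V_N$ for
$\psi(\frac12\trd(xy))$, and $x\mapsto x[g]$ multiplies it by $\nu(g)^{2N-1}$.
We use the invariant measures $\dm x=|\det x|^{1-2N}dx$ on $X_N$ and
$\nu(g)^{-2N}\prod dg_{ij}$ on $G_N$. In the coordinates above,
\begin{equation}\label{jac}
\dm\bx=(|\det x|/|\det x'|)^{2n}\,\dm x\,\dm x'\,du .
\end{equation}

Let $P_0$ be the upper triangular subgroup of $G_N$, with unipotent radical $U$
and modulus $\delta$, and let $w_0$ be the antidiagonal permutation matrix. An
$N$-tuple $\mu$ of characters of $F^\times$, not necessarily unitary, defines
the character $\prod\mu_i(\Nrd\,p_{ii})$ of $P_0$. Let $I(\mu)$ be its smooth
normalised induction. We put $\int_{P_0\backslash G_N}f=\int_Uf(w_0u)\,du$. This
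gives a pairing $(f,f')=\int ff'$ between $I(\mu)$ and $I(\mu^{-1})$.

Let $d_i(x)$ be the determinant of the upper left block of size $i$ of
$x\in X_N$, with $d_0=1$. Where no $d_i$ vanishes, we have $x=\diag(t_i)[u]$ with
$t_i=d_i/d_{i-1}$ and $u\in U$, and we set
\[
\omega_\mu(x)=\prod_{i=1}^N\mu_i(t_i)\,|t_i|^{2i-N-1}.
\]
Then $\omega_\mu(x[p])=(\mu\delta^{-1/2})(p)\,\omega_\mu(x)$ for $p\in P_0$, and
\begin{align}
\label{inv}\omega_\mu(x^{-1})&=\omega_{w_0\mu^{-1}}(x[w_0]),\\
\label{prod}\omega_{(\mu\nu^{z/2},\,\mu'\nu^{-z/2})}(\bx)
&=\omega_\mu(x)\,\omega_{\mu'}(x')\,(|\det x|/|\det x'|)^{z/2-n},
\end{align}
where $\mu,\mu'$ are $n$-tuples in the second formula.

\subsection{}\label{global}
Return to $B$ and $k$, and fix a maximal order of $B$. Hermitian forms over $B$
are classified by their rank and signatures. Thus the $G(k)$-orbits on $X(k)$
correspond bijectively to the $G(\A)$-orbits on $X(\A)$, and \eqref{defP} defines
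a bounded smooth function.

We give $G(\A)$ and $X(\A)$ their Tamagawa measures, with convergence factors
$\zeta_v(1)$. If we use the measures of \S\ref{local} at the places of a large
enough finite set $S$, then $\prod_{v\notin S}G(\Oo_v)$ and
$\prod_{v\notin S}X(\Oo_v)$ have volumes $1/\Delta_G^S$ and $1/\Delta_X^S$, where
\[
\Delta^S_G=\operatorname*{Res}_{s=1}\zeta_k^S(s)\prod_{i=2}^{2n}\zeta_k^S(i),\qquad
\Delta^S_X=\operatorname*{Res}_{s=1}\zeta_k^S(s)\prod_{i=2}^{n}\zeta_k^S(2i-1).
\]
Write $[G]=G(k)\backslash G(\A)=A\times[G]^1$, where $A\simeq\R_{>0}$ is central
and carries the measure $d\nu/\nu$. The groups $G$ and $H_\xi$ have Tamagawa
number $1$. So $[G]^1$ has volume $1$, and
\begin{equation}\label{unfold}
\int_{[G]}\varphi(g)\sum_{\xi\in X(k)}\Psi(\xi[g])\,dg
=\int_{X(\A)}\Psi(x)P_\varphi(x)\,\dm x
\end{equation}
for integrable $\Psi$. For a Hecke character $\chi$, put
$\varphi\chi=\varphi\cdot(\chi\circ\Nrd)$. Put also
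$\varphi^\dagger=\overline{\varphi\circ\theta}$. Since
$H_{-\xi^{-1}}=\theta(H_\xi)$, we have
\begin{equation}\label{dagger}
P_{\varphi\chi}(x)=\chi(\det x)P_\varphi(x),\qquad
P_{\varphi^\dagger}(x)=\overline{P_\varphi(-x^{-1})}.
\end{equation}

\section{Preliminaries on representations and $L$-functions}

\subsection{}\label{prelimJL}
We work with smooth vectors. The Jacquet--Langlands correspondence \cite{Ba,BR}
injects the discrete spectrum of $G_N(\A)$ into that of $\GL_{2N}(\A)$, and
preserves the local components where $B$ splits. By \cite{MW1}, the latter
spectrum consists of the $\Speh(\sigma,m)$ with $\sigma$ unitary cuspidal. The
Satake parameters of $\Speh(\sigma,m)$ are those of
$\sigma\nu^{(m-1)/2}\boxplus\dots\boxplus\sigma\nu^{(1-m)/2}$. Every
$\Speh(\tau,2)$ is the transfer of some $\Pi$, and $\Pi$ is cuspidal unless $n$ is
even and $\tau$ is a transfer from $G_{n/2}(\A)$. If
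$\tau_v=\chi_1\times\dots\times\chi_n$, then $\Pi_v\simeq I(\chi)$.

From now on $\Pi$ and $\tau$ are as in Theorem \ref{MAIN1}. The cuspidal
representation $\Pi^\dagger=\{\varphi^\dagger:\varphi\in\Pi\}$ has the same
components as $\Pi$ at all split finite places.

The space $\mathrm{Hom}_{G(k_v)}(\pi,C^\infty(X(k_v)))$ has dimension at most $1$
for irreducible $\pi$ if $v$ is finite \cite{HR,Ve}, and also if $v=\infty$ and
$B\otimes\R$ is split \cite{AS}.

\subsection{}\label{RS}
Let $\sigma,\sigma'$ be unitary cuspidal representations of $\GL_n(\A)$. Suppose
that they and $\psi$ are unramified outside $S$. We use the following facts
\cite{JS,Sh}. One has
\begin{equation}\label{FE}
L^S(s,\sigma\times\sigma')=\prod_{v\in S}\gamma(s,\sigma_v\times\sigma'_v,\psi_v)
\cdot L^S(1-s,\sigma^\vee\times\sigma'^\vee).
\end{equation}
The function $L^S(s,\sigma\times\sigma')$ has no zero for $\Re(s)\ge1$ and no pole
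for $\Re(s)>1$. It has a pole at $s=1$ only if $\sigma'\simeq\sigma^\vee$, and
then it has a simple pole. The exponents of $\sigma_v$ lie in
$(-\frac12,\frac12)$, so the local $L$-factors are finite at $s=1$. As usual
$L(s,\tau,\Ad)=L(s,\tau\times\tau^\vee)/\zeta_k(s)$.

\subsection{}
Suppose that $F$ is $p$-adic, with ring of integers $\Oo$, uniformiser $\varpi$
and residue cardinality $q$, that $D$ is split, and that $\psi$ and $\mu$ are
unramified. Put $K=G_N(\Oo)$. Hironaka and Sato \cite{HS} prove the following.
First,
\begin{equation}\label{HS}
\int_{X_N(\Oo)}\omega_\mu(x)\,dx=(1-q^{-1})^N\prod_{i<j}
\frac{L(-1,\mu_i/\mu_j)}{L(1,\mu_i/\mu_j)}.
\end{equation}
Next, $\Omega_\mu(x)=\int_K\omega_\mu(x[g])\,dg\big/\int_K\omega_\mu(1[g])\,dg$ is a
symmetric Laurent polynomial in the $\mu_i(\varpi)$. It spans the space of
$K$-invariant functions on $X_N$ which have the Hecke eigenvalues of $I(\mu)$.
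Finally, for $m_1\ge\dots\ge m_N$, its integral against $\dm x$ over the
$K$-orbit of $\diag(\varpi^{m_i})$ is
$\vol(X_N(\Oo))\,q^{\sum m_i(N+1-2i)}P_m(\mu(\varpi);q^{-2})$, where $P_m$ is the
Hall--Littlewood polynomial.

\begin{lemm}\label{unram}
For unramified $n$-tuples $\mu,\mu'$ and for $\Re(s)$, $\Re(z)$ large,
\begin{align}
\label{ur1}\int_{V(\Oo)}\Omega_\mu(x)|\det x|^{s+n-1}\dm x
&=\vol(X(\Oo))\prod_iL(s,\mu_i),\\
\label{ur2}\int_{X_{2n}(\Oo)}\Omega_\mu(x)\Omega_{\mu'}(x')|\det x|^{z-2n}d\bx
&=\vol(X(\Oo))^2\prod_{i,j}\frac{L(z-1,\mu_i/\mu'_j)}{L(z+1,\mu_i/\mu'_j)}.
\end{align}
\end{lemm}

\begin{proof}
Formula \eqref{ur1} is the identity
$\sum_mt^{\sum(i-1)m_i}P_m(y;t)=\prod(1-y_i)^{-1}$ of \cite{Mac} III.3, Example 1.
In the domain where \eqref{HS} converges, \eqref{ur2} follows by averaging
\eqref{prod} over $K\times K$ and applying \eqref{HS} for $N=2n$ and $N=n$. Both
sides of \eqref{ur2} are power series in $q^{-z}$ whose coefficients are Laurent
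polynomials in $\mu(\varpi)$ and $\mu'(\varpi)$, so it holds in general. (Compare
\cite{Of} and \cite{MSSS}.)
\end{proof}

\section{The residue of the open intertwining period}\label{S4}

\subsection{}
Let $\chi$ be a unitary Hecke character, $\varphi\in\Pi\chi$, $\varphi'\in\Pi$ and
$\Psi\in C_c^\infty(X_{2n}(\A))$. Define
\[
J(z)=\int_{X(\A)^2}\int_{U_Q(\A)}\Psi(\diag(x,x')[u])\,P_\varphi(x)P_{\varphi'^\dagger}(x')
\Big(\frac{|\det x|}{|\det x'|}\Big)^{z/2+n}du\,\dm x\,\dm x'
\]
and, when $\chi=1$,
\[
C=\int_{G(\A)}\int_{V(\A)}\Psi\begin{pmatrix}0&b\\b^*&y\end{pmatrix}
\langle\varphi,\Pi(\theta(b))\varphi'\rangle\,\nu(b)^{1/2-n}\,dy\,db .
\]

\begin{prop}\label{residue}
The integral $J(z)$ converges absolutely for $\Re(z)$ large and extends
meromorphically to $\C$. If $\tau\chi\not\simeq\tau$, it is holomorphic at $z=1$.
If $\chi=1$, it has at most a simple pole there, with residue $-C$.
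\end{prop}

The proof occupies the rest of the section.

\subsection{}
Let $K$ be the standard maximal compact subgroup of $G_{2n}(\A)$. For
$u\in U_Q(\A)$, $m=(g_1,g_2)\in M(\A)$ and $\kappa\in K$, put
$H_Q(um\kappa)=\frac12\log(\nu(g_1)/\nu(g_2))$. The modulus of $Q(\A)$ is
$e^{4nH_Q}$. Let $f$ be a smooth function on $U_Q(\A)M(k)\backslash G_{2n}(\A)$
such that each $m\mapsto f(m\kappa)$ belongs to $\Pi\chi\otimes\Pi^\dagger$. Set
$f_z=e^{(z+2n)H_Q}f$, and let $E(z)$ be the associated Eisenstein series. It is
meromorphic in $z$, with values in the functions of uniform moderate growth
(\cite{MW2}, and \cite{La} for smooth $f$). Its only non-zero constant term along
a proper standard parabolic subgroup is $f_z+(M(z)f)_{-z}$, along $Q$.

\begin{lemm}\label{holo}
The functions $E(z)$ and $M(z)f$ are holomorphic at $z=1$.
\end{lemm}

\begin{proof}
It is enough to treat $E(z)$. If it had a pole, its leading Laurent coefficient
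would be square-integrable modulo the centre, by Langlands' criterion. We would
get a discrete representation of $G_{2n}(\A)$ whose transfer has the Satake
parameters of $\tau\chi\nu\boxplus\tau\chi\boxplus\tau\boxplus\tau\nu^{-1}$. This
transfer is some $\Speh(\sigma,m)$, whose cuspidal constituents have distinct
exponents. This contradicts the uniqueness of isobaric decompositions \cite{JS}.
\end{proof}

Put $\Theta_\Psi(g)=\sum_{\xi\in X_{2n}(k)}\Psi(\xi[g])$. This function has
moderate growth, and $\nu(g)^{\pm1}$ is bounded on its support. The truncated
series $\Lambda^TE(z)$ is rapidly decreasing, locally uniformly in $z$ \cite{Ar}.
Hence
\[
\mathcal I(z)=\int_{[G_{2n}]}\Lambda^TE(z)(g)\,\Theta_\Psi(g)\,dg
\]
is meromorphic on $\C$ and holomorphic at $z=1$. For $\Re(z)$ large,
$\Lambda^TE(z)$ is the sum over $Q(k)\backslash G_{2n}(k)$ of the translates of
$f_z1_{H_Q\le T}-(M(z)f)_{-z}1_{H_Q>T}$. Let $\Theta_\Psi^Q$ be the constant term
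of $\Theta_\Psi$. For a suitable Haar measure on $G_{2n}(\A)$ we obtain
\begin{multline}\label{twoterms}
\mathcal I(z)=\int_K\int_{[M],\,H_Q\le T}f(m\kappa)e^{(z-2n)H_Q(m)}\Theta^Q_\Psi(m\kappa)\,dm\,d\kappa\\
-\int_K\int_{[M],\,H_Q>T}M(z)f(m\kappa)e^{(-z-2n)H_Q(m)}\Theta^Q_\Psi(m\kappa)\,dm\,d\kappa .
\end{multline}
For $\Re(z)$ large, both integrals converge absolutely, even with $|\Psi|$ in place
of $\Psi$. Indeed $\Theta^Q_{|\Psi|}$ has moderate growth, cusp forms decrease
rapidly on $[M]^1$, and the exponential controls the remaining direction. This
justifies the rearrangements below.

Put $\phi=\varphi\otimes\varphi'^\dagger$. Given $h\in C^\infty(K)$, take
$f(um\kappa)=\int_{K\cap Q(\A)}h(p\kappa)\phi(mm_p^{-1})\,dp$, where $m_p$ is the
Levi part of $p$. The first term of \eqref{twoterms} becomes
\begin{equation}\label{first}
\int_{[M],\,H_Q\le T}\phi(m)e^{(z-2n)H_Q(m)}\Theta^Q_{\Psi}(m)\,dm,
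\end{equation}
with $\Psi$ replaced by $\int_Kh(\kappa)\Psi(\,\cdot\,[\kappa])\,d\kappa$. By
\cite{DM}, every test function is a finite sum of functions of this form. So
\eqref{first} is always a finite sum of first terms of \eqref{twoterms}.

\subsection{}
We split the sum $\Theta_\Psi$ in \eqref{first} according to the rank $r$ of the
upper left block of $\xi$.

\emph{The case $r=n$.} The group $U_Q(k)$ acts freely on these points, with
representatives $\diag(\xi_1,\xi_2)$. On the support of the integrand,
$\nu(g_1)=|\det\xi_1[g_1]|$ is bounded above and $\nu(g_1)\nu(g_2)$ is bounded
below. Thus $H_Q$ is bounded above. For $T$ large the condition $H_Q\le T$ can be
dropped, and \eqref{unfold} shows that the contribution is $J(z)$.

\emph{The case $0<r<n$.} Let $W\subset B^{2n}$ be the subspace stabilised by $Q$,
and let $W_0=W\cap W^\perp$, orthogonality being defined by $\xi$. Then
$0\ne W_0\ne W$. Let $R$ be the unipotent radical of the stabiliser of $W_0$ in the
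isometry group of $\xi$. As $W_0\subset W\subset W_0^\perp$, it is a normal subgroup
of the stabiliser $Q_\xi$ of $\xi$ in $Q$. It maps onto
$\mathrm{Hom}(W_0^\perp/W_0,W_0)$, and $W_0^\perp/W_0=W/W_0\oplus W^\perp/W_0$. So
its image in $M$ is the unipotent radical of a proper parabolic subgroup. The
$Q(k)$-orbit of $\xi$ contributes an integral over $Q_\xi(k)\backslash Q(\A)$.
Integrating first over $[R]$, we get $0$ because $\phi$ is cuspidal.

\emph{The case $r=0$.} Here the block $b$ runs over $G(k)$, and $U_Q$ acts
transitively on the block $y$ by translations. Put
$\Psi^0(b)=\int_{V(\A)}\Psi\left(\begin{smallmatrix}0&b\\b^*&y\end{smallmatrix}\right)dy$.
These points contribute
\[
\nu(g_2)^{1-2n}\sum_{\beta\in G(k)}\Psi^0(g_1^*\beta g_2)
\]
to $\Theta_\Psi^Q(g_1,g_2)$. Unfold the integral over $g_2$ and write
$g_2=\theta(g_1)b$. Then $H_Q=\log\nu(g_1)-\frac12\log\nu(b)$ and
$e^{(z-2n)H_Q}\nu(g_2)^{1-2n}=e^{(z-1)H_Q}\nu(b)^{1/2-n}$. Let $\chi\circ\Nrd$ be
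equal to $\nu^{it}$ on $A$. Integrating over $g_1\in A\times[G]^1$, we find
\begin{equation}\label{closed}
\frac{e^{(z-1+it)T}}{z-1+it}\int_{G(\A)}\Psi^0(b)\,
\langle\varphi,\Pi(\theta(b))\varphi'\rangle\,\nu(b)^{(1+it)/2-n}\,db .
\end{equation}

\subsection{}
The same analysis applies to the second term of \eqref{twoterms}, for each $\kappa$.
There only $r=0$ contributes when $T$ is large. The result is
$e^{-(z+1+it)T}/(z+1+it)$ times a continuous linear form evaluated at $M(z)f$. This
is meromorphic, and holomorphic at $z=1$ by Lemma \ref{holo}.

It follows that the sum of $J(z)$ and \eqref{closed} is meromorphic on $\C$ and
holomorphic at $z=1$. If $\chi=1$, then \eqref{closed} has residue $C$. If
$\tau\chi\not\simeq\tau$, then \eqref{closed} is holomorphic at $z=1$: either
$t\ne0$, or $t=0$ and $\Pi\chi$ is orthogonal to $\Pi$. This proves Proposition
\ref{residue}.

\section{Proof of Theorem \ref{MAIN1}}\label{S5}

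\subsection{}
Take $\chi=1$, $\varphi=\varphi'\neq0$, and $\Psi\ge0$ non-zero at $\iota(0)$ and
supported near it. Then $C\ne0$, so $P_\varphi\ne0$ by Proposition \ref{residue}.
Multiplicity one at the finite places now gives the factorisation of
$\varphi\mapsto P_\varphi$.

Let $S\ni\infty$ be a finite set of places outside which $B$, $\tau$ and $\psi$ are
unramified. For $v\notin S$, let $\Omega_v$ be the spherical function attached to
the Satake parameter of $\tau_v$. We scale the $\ell_v$ and the inner products so
that
\[
P_\varphi(x)=\prod_{v\in S}\ell_v(\varphi_v)(x_v)\prod_{v\notin S}\Omega_v(x_v),
\qquad \langle\varphi,\varphi'\rangle=\prod_{v\in S}\langle\varphi_v,\varphi'_v\rangle_v
\]
on vectors which are spherical outside $S$. The functions $\ell_v(\varphi_v)$ are
bounded, so $Z_v$ converges for $\Re(s)\ge2n-1$. Let $Z_v^\chi$ be the same integral
with an extra factor $\chi_v(\det x)$.

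\begin{lemm}\label{slice}
Let $\chi$ be a unitary Hecke character unramified outside $S$. The function
\[
\frac{L^S(s,\tau\chi\times\tau^\vee)}{L^S(s+2,\tau\chi\times\tau^\vee)}
\prod_{v\in S}Z_v^\chi(s,\Phi_v,\varphi_v,\varphi'_v)
\]
extends meromorphically to $\C$. It is holomorphic at $s=0$ if
$\tau\chi\not\simeq\tau$. If $\chi=1$, it has at most a simple pole there, with residue
$-(\Delta_X^S)^2(\Delta_G^S)^{-1}\prod_{v\in S}\Phi_v(0)\langle\varphi_v,\varphi'_v\rangle_v$.
\end{lemm}

\begin{proof}
Write $k_S=\prod_{v\in S}k_v$ and $\Phi=\prod\Phi_v$. Let $Z_S$ be the product of the
$Z_v^\chi$, viewed as a sesquilinear form in $\varphi\in\Pi\chi$ and $\varphi'\in\Pi$,
spherical outside $S$. We apply Proposition \ref{residue} to a function $\Psi$ which
is the characteristic function of $X_{2n}(\Oo_v)$ at each $v\notin S$. By
\eqref{jac}, \eqref{dagger} and \eqref{ur2}, the places outside $S$ contribute
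\[
(\Delta_X^S)^{-2}\,L^S(z-1,\tau\chi\times\tau^\vee)/L^S(z+1,\tau\chi\times\tau^\vee)
\]
to $J(z)$. They contribute $(\Delta_G^S)^{-1}$ to $C$.

Choose $h\in C_c^\infty(Q(k_S))$, and let $\Psi_S(\bx)\,\dm\bx$ be the image of
$\Phi(x)h(p)\,dx\,dp$ under the submersion $(x,p)\mapsto\iota(x)[p]$. The Schur
complement of $x$ in $\iota(x)$ is $-x^{-1}$, and
$|\det x|^{z-2n}dx=|\det x|^{z-1}\dm x$. So \eqref{jac} and \eqref{dagger} show that
the places of $S$ contribute
\[
\int h(p)\,(\nu(g_1)/\nu(g_2))^{z/2-n}\,Z_S(z-1,\Phi,g_1\varphi,\theta(g_2)\varphi')\,dp
\]
to $J(z)$, where $g_1,g_2$ are the diagonal blocks of $p$.

Let $\delta_0$ be the Dirac function at $0$. On the set $x=0$ we have
$\delta_0(x)\,\dm\bx=\nu(b)^{1-2n}dy\,db$, with $db$ the Haar measure of $G(k_S)$. The
factor of $C$ at $S$ is therefore the integral of
$\delta_0(x)\langle\varphi,\theta(b)\varphi'\rangle\nu(b)^{n-1/2}$ against
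$\Psi_S(\bx)\,\dm\bx$. Now $\delta_0(x[g_1])=\nu(g_1)^{1-2n}\delta_0(x)$, and the block
$b$ of $\iota(0)[p]$ is $g_1^*g_2$. So this factor is
\[
\Phi(0)\int h(p)\,(\nu(g_1)/\nu(g_2))^{1/2-n}\,
\langle g_1\varphi,\theta(g_2)\varphi'\rangle\,dp .
\]

Write $G(k_S)=A\times G(k_S)^1$, and take for $h$ a product of functions on $U_Q(k_S)$,
on $A\times A$ and on the two copies of $G(k_S)^1$. The two displayed integrals become
$\Xi(z)Z_S(z-1,\Phi,\varphi_1,\varphi_1')$ and
$\Xi(1)\Phi(0)\langle\varphi_1,\varphi'_1\rangle$. Here $\Xi$ is entire, and we can
arrange that $\Xi(1)\ne0$. The vectors $\varphi_1,\varphi'_1$ are the convolutions of
$\varphi,\varphi'$ with arbitrary test functions on $G(k_S)^1$. Every smooth vector is
a finite sum of such convolutions \cite{DM}, and the lemma follows with $s=z-1$.
\end{proof}

\subsection{}
We now isolate one place.

\begin{lemm}\label{oneplace}
For every place $v$, the function $Z_v$ extends meromorphically to $\C$, and
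$\gamma(s,\tau_v\times\tau_v^\vee,\psi_v)Z_v$ is holomorphic at $s=0$.
\end{lemm}

\begin{proof}
We may assume that $S$ contains $v$ and another finite place. We claim that there is a
unitary Hecke character $\chi$ with $\chi_v=1$ such that
\begin{equation}\label{general}
L(s,\tau_w\chi_w\times\tau_w^\vee)\ \text{is finite at $s=0$ for all $w\in S\setminus\{v\}$.}
\end{equation}
To prove this, we count the Archimedean places $w$ separately. For each $w$, condition
\eqref{general} excludes finitely many unitary characters $\chi_w$. Let $Y$ be the
group of unitary Hecke characters trivial on $k_v^\times$. The subgroup of those which
are also trivial on $k_w^\times$ has infinite index in $Y$. For finite $v$ this holds
because $k^\times k_v^\times$ is closed in $\A^\times$ and $k_w^\times$ injects into the
quotient. For $v=\infty$, compose the norm with the even Dirichlet characters whose
conductor is a power of the prime below $w$. By B.~H.~Neumann's lemma, $Y$ is not a
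finite union of cosets of subgroups of infinite index. The claim follows.

Add to $S$ the places where $\chi$ is ramified. The new local $L$-factors are $1$, so
\eqref{general} still holds. It implies that $\tau\chi\not\simeq\tau$, and that the
$\gamma$-factors at $w\ne v$ are finite and non-zero at $s=0$. By \S\ref{RS}, the
quotient of $L$-functions in Lemma \ref{slice} is thus
$\gamma(s,\tau_v\times\tau_v^\vee,\psi_v)$ times a meromorphic function which is finite
and non-zero at $0$. For $w\ne v$, take $\varphi_w=\varphi_w'$ and let $\Phi_w$ have
small support in $X(k_w)$, so that $Z_w^\chi$ is entire and non-zero at $0$. Lemma
\ref{slice} now gives the result.
\end{proof}

\subsection{}
By Lemma \ref{oneplace}, the limit on the left of \eqref{schur} exists. Call it $z_v$.
We apply Lemma \ref{slice} with $\chi=1$ and use \eqref{FE}. The residue of
$L^S(1-s,\tau\times\tau^\vee)$ at $s=0$ is
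$-\operatorname{Res}_{s=1}L^S(s,\tau\times\tau^\vee)$. We get
\[
\prod_{v\in S}z_v(\Phi_v,\varphi_v,\varphi'_v)
=c^S\prod_{v\in S}\Phi_v(0)\langle\varphi_v,\varphi'_v\rangle_v,\qquad
c^S=\frac{(\Delta_X^S)^2}{\Delta_G^S}\cdot
\frac{L^S(2,\tau\times\tau^\vee)}{\operatorname{Res}_{s=1}L^S(s,\tau\times\tau^\vee)}.
\]
The data at the various places are independent and $c^S>0$. Hence \eqref{schur} holds
at each $v\in S$, with $\prod_{v\in S}\kappa_v=c^S$. Since $S$ may contain any given
place, this proves (1). In the situation of (2),
\[
\frac{|P_\varphi(x)|^2}{\langle\varphi,\varphi\rangle}
=\prod_{v\in S}|\kappa_v|\,\alpha_v(\varphi_v,x_v)=c^S\prod_{v\in S}\alpha_v(\varphi_v,x_v).
\]
Inserting the values of $\Delta_X^S$ and $\Delta_G^S$ gives \eqref{mainformula}. \qed

\section{Principal series at a ramified place}\label{S6}

In this section $F$ is $\R$ or a $p$-adic field, and $D$ is a division algebra. We drop
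$\psi$ from the $\gamma$-factors.

\subsection{}\label{poisson}
Let $\Dd(\mu)$ be the space of generalised functions $T$ on $X_N$ such that
$T(x[p])=(\mu\delta^{-1/2})(p)T(x)$ for $p\in P_0$. By Frobenius reciprocity it
identifies with the space of $G_N$-maps from $I(\mu)$ to $C^\infty(X_N)$. The function
$\omega_\mu$ is a product of complex powers of polynomials. It therefore extends to a
meromorphic family of elements of $\Dd(\mu)$. The corresponding map is the Poisson
transform
\[
\Pp_\mu f(x)=\int_{P_0\backslash G_N}f(g)\,\omega_\mu(x[g^{-1}])\,dg .
\]
Away from the poles, $\Pp_\mu f$ has moderate growth, locally uniformly in $\mu$.
Elements of $\Dd(\mu)$ can be pulled back by any map which is transverse to the
$P_0$-orbits, and this preserves holomorphy in $\mu$.

There are finitely many $P_0$-orbits on $X_N$, and each contains a monomial matrix. We
call the involution $\sigma$ underlying this matrix the \emph{type} of the orbit. The
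open orbits are those of type $1$. A character $\rho$ of $F^\times$ is called
\emph{integral} if $\rho(t^2)=|t|^{2m}$ for some $m\in\Z$ and all $t$. We call $\mu$
\emph{generic} if no $\mu_i/\mu_j$ with $i\ne j$ is integral.

\begin{lemm}\label{bruhat}
If an orbit of type $\sigma$ is open in the support of some $T\in\Dd(\mu)$, then every
$\mu_i/\mu_{\sigma(i)}$ is integral. For generic $\mu$, an element of $\Dd(\mu)$ is thus
determined by its restriction to the open orbits.
\end{lemm}

\begin{proof}
Let $\sigma(i)\ne i$ and $t\in F^\times$. The diagonal matrix with entries $t$, $t^{-1}$
at $i$, $\sigma(i)$ and $1$ elsewhere fixes the monomial point of the orbit. By Bruhat's
theory, the value of $\mu\delta^{-1/2}$ on it has the form $|t|^mt^{m'}$. The first
factor comes from the determinant of the normal space. The second is a weight of a
symmetric power of that space, and $m'=0$ if $F$ is $p$-adic. The normal space is a sum
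of spaces of matrix entries. The diagonal entries have even weight and the others have
dimension $4$, so $m$ is even. Since $\Nrd(t)=t^2$, taking $t=-1$ shows that $m'$ is
even. Hence $\mu_i/\mu_{\sigma(i)}$ is integral.
\end{proof}

\subsection{}
For a character $\rho$ of $F^\times$, put $a(\rho)=-\gamma(1,\rho)/\gamma(-1,\rho)$. For
a permutation $w$, let $\overline U_w$ be the group of lower triangular matrices in
$w^{-1}Uw$. Functional equations of the following kind go back to Oshima--Sekiguchi
\cite{OS} and Hironaka \cite{Hi}. We need the exact constant.

\begin{lemm}\label{rankone}
As meromorphic functions of $\mu$,
\[
\int_{\overline U_w}\omega_\mu(x[u^{-1}])\,du
=\prod_{i<j,\ w(i)>w(j)}a(\mu_i/\mu_j)\cdot\omega_{w\mu}(x[w^{-1}]).
\]
The left side denotes the continuation of the standard intertwining integral, applied to
the section $g\mapsto\omega_\mu(x[g^{-1}])$ of $I(\mu^{-1})$ after integration against a
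test function in $x$.
\end{lemm}

\begin{proof}
We may assume that $w$ is a simple reflection. By Lemma \ref{bruhat}, it is enough to
compare the two sides where $x[w^{-1}]$ lies in an open orbit. Only one minor depends on
$u$, so we may take $N=2$. Let $t_1,t_2$ be the coordinates of $x[w^{-1}]$ and let
$\rho=\mu_1/\mu_2$. The left side is
\[
\mu_2(t_1t_2)|t_1t_2|\int_D(\rho\nu^{-2})(t_1\Nrd(b)+t_2)\,db,
\]
where each singularity is regularised by analytic continuation. The image of $db$ under
$\Nrd$ is $-\gamma(2,1)|r|\,dr$ if $F$ is $p$-adic, and $-\gamma(2,1)(|r|+r)\,dr$ if
$F=\R$. (For the standard $\psi$, the constant $-\gamma(2,1)$ is $q^{-1}+q^{-2}$ or
$2\pi^2$.) We use the regularised beta integral
\[
\int_F\rho_1(r)\rho_2(1-r)\frac{dr}{|r|\,|1-r|}
=\frac{\gamma(0,\rho_1\rho_2)}{\gamma(0,\rho_1)\gamma(0,\rho_2)}
\]
with $\rho_1=\nu^2$ and $\rho_2=\rho\nu^{-1}$. The term $r\,dr$ contributes nothing,
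because $\gamma(s,\sgn)$ has a pole at $s=2$. The integral over $D$ is thus
$a(\rho)\rho(t_2)|t_1|^{-2}$, as required.
\end{proof}

\begin{lemm}\label{entire}
The family $\omega_\mu^\natural=\omega_\mu\big/\prod_{i<j}L(-1,\mu_i/\mu_j)$ is holomorphic
for all $\mu$.
\end{lemm}

\begin{proof}
Suppose that it has a pole along an irreducible hypersurface. At a general point of this
hypersurface, the leading Laurent coefficient is a non-zero element of $\Dd(\mu)$ which
vanishes on the open orbits. By Lemma \ref{bruhat}, some $\mu_i/\mu_j$ with $i<j$ is
constant and integral on the hypersurface. At a general point no other ratio is
integral, apart from its inverse.

The rank one intertwining operators and the factors $a^{\pm1}$ are holomorphic at
non-integral characters. So Lemma \ref{rankone} allows us to move $j$ next to $i$ without
changing the order of the pole. Assume then that $j=i+1$. On the open set where
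$d_l\neq0$ for all $l\ne i$, the function $d_i$ is a submersion, and
$\omega_\mu/L(-1,\mu_i/\mu_{i+1})$ is holomorphic by Tate's theory. This open set contains
the orbits of types $1$ and $(i,i+1)$. The leading coefficient vanishes on it, so it is
zero by Lemma \ref{bruhat}. This is a contradiction.
\end{proof}

\subsection{}
Call an $n$-tuple $\chi$ \emph{admissible} if the $\chi_i$ have exponents in
$(-\frac12,\frac12)$ and, when $F=\R$, distinct restrictions to $\R_{>0}$. Then
$L(-1,\chi_i/\chi_j)$ is finite for $i\ne j$. So $\Pp_\chi$ and $\Pp_{\chi^{-1}}$ are defined,
and they are non-zero.

\begin{prop}\label{kappa}
Let $\chi$ be admissible, $f\in I(\chi)$, $f^\vee\in I(\chi^{-1})$ and
$\Phi\in C_c^\infty(V)$. The meromorphic continuation of
\[
\prod_{i,j}\gamma(s,\chi_i/\chi_j)\int_X\Phi(x)\,\Pp_\chi f(x)\,
\Pp_{\chi^{-1}}f^\vee(x)\,|\det x|^s\,\dm x
\]
takes the value $\Phi(0)\,(f,f^\vee)\prod_{i\ne j}\gamma(-1,\chi_i/\chi_j)^{-1}$ at $s=0$.
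\end{prop}

\begin{proof}
\emph{Step 1: reduction to generic $\chi$.} For flat sections $f\in I(\chi)$ and
$f'\in I(\eta)$, set $Z(\chi,\eta)=\int_X\Phi\cdot\Pp_\chi f\cdot\Pp_\eta f'\,\dm x$. Put
\[
\mu=(\chi_1\nu^{1/2},\dots,\chi_n\nu^{1/2},\eta_n^{-1}\nu^{-1/2},\dots,\eta_1^{-1}\nu^{-1/2}),
\qquad \epsilon=\prod_i\eta_i(-1).
\]
Let $K$ be the standard maximal compact subgroup of $G$. By \eqref{inv} and \eqref{prod},
for $g,g'\in K$,
\begin{equation}\label{kernel}
\epsilon\,\omega_\mu\big(\iota(x)[\diag(g^{-1},g'^*w_0)]\big)
=\omega_\chi(x[g^{-1}])\,\omega_\eta(x[g'^{-1}])\,|\det x|^{1-2n}.
\end{equation}
The map $V\times K\times K\to X_{2n}$ which appears here is transverse to the $P_0$-orbits,
since $Q=(K\times K)P_0$. By Lemma \ref{entire},
$\prod_{i,j}\gamma(0,\chi_i\eta_j)Z(\chi,\eta)$ is holomorphic at $(\chi,\chi^{-1})$ for
admissible $\chi$. We must compute its value there. By continuity, we may assume that
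$\chi$ is generic and that $I(\chi)$ is irreducible.

\emph{Step 2: the support of the residue.} We first work at $\eta=w_0\chi^{-1}$. Let $R$ and
$r(\Phi,f,f')$ be the values at this point of $\epsilon\,\omega_\mu$ and $Z(\chi,\eta)$, each
multiplied by $\prod_i\gamma(0,\chi_i\eta_{n+1-i})$. Thus $R$ is a multiple of
$\omega_\mu^\natural$, at a point where $\mu_i/\mu_{n+i}=\nu$ for all $i\le n$.

Let $Y_i\subset X_{2n}$ be the closed $P_0$-stable set where the upper left block of size
$i\times(n+i-1)$ has rank less than $i$. It contains the orbits of type $(i,n+i)$. On the
hypersurface $\mu_i/\mu_{n+i}=\nu$, the family $\omega_\mu^\natural$ vanishes on the open
orbits. By Lemma \ref{bruhat} it is supported in $Y_i$ at a general point, hence at every
point. So $R$ is supported in $\bigcap Y_i$. By the same lemma, the type of an orbit which
is open in the support of $R$ is a product of transpositions $(i,n+i)$. If $(i,n+i)$ were
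missing, the orbit would not lie in $Y_i$. Hence $R$ is supported in the set where the
block $x$ is zero.

The map $\iota$ is transverse to the $P_0$-orbits, since every matrix is the sum of an upper
and a lower triangular one. Both $R(\iota(x))\,dx$ and $\Phi\mapsto r(\Phi,f,f')$ are
distributions on $V$ supported at $0$. They are invariant under the centre of $G$, by
\eqref{kernel}. So they are multiples of the Dirac measure. Write
$R(\iota(x))=c\,\delta_0(x)$.

The form $r$ is $G$-invariant. It is therefore a multiple of $\Phi(0)(f,M(w_0)f')$, where
$M(w_0)f'(g)=\int_Uf'(w_0ug)\,du$. To find the multiple, take $f$ supported near $P_0$ and
$f'$ near $P_0w_0$. Then
\[
Z(\chi,\eta)=\int_{P_0\backslash G}\int_Uf(g)f'(w_0ug)
\int_X\Phi(x[ug])\,\omega_\chi(x)\,\omega_\eta(x[w_0])\,\dm x\,du\,dg,
\]
and $(g,u)$ runs over a compact set. By \eqref{kernel} with $g=1$ and $g'=w_0$, we get
\begin{equation}\label{rform}
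r(\Phi,f,f')=c\,\Phi(0)\,(f,M(w_0)f').
\end{equation}

\emph{Step 3: the constant $c$.} We apply Lemma \ref{rankone} to the permutation
$w(i)=2i-1$, $w(n+i)=2i$. Identify $\overline U_w$, through its lower left block, with the
space of strictly upper triangular matrices $u$ of size $n$. The intertwining operator is
holomorphic at our point, and the constant in the lemma is
$\prod_{i<j}a(\nu\chi_j/\chi_i)$.

Let $\bx$ be close to $\iota(0)$, and let $e_1,\dots,e_{2n}$ be the standard basis. If
$\bx[u^{-1}]$ lies in the support of $R$, the vectors $e_j-\sum_{i<j}e_{n+i}u_{ij}$ for
$j\le n$ are pairwise orthogonal for $\bx$. This determines the columns of $u$ one after the
other, by linear systems whose matrices are close to the identity. So $u$ is a smooth
function of $\bx$, close to $0$. The intertwining integral of $R$ thus has compact support
near $\iota(0)$. It needs no continuation, and it can be restricted to the slice. As
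$\iota(x)[u^{-1}]=\iota(x-u-u^*)$, its restriction is
\[
\int c\,\delta_0(x-u-u^*)\,du=c\prod_i\delta_0(x_{ii}).
\]
On the other side, the Gram--Schmidt process shows that $\iota(x)[w^{-1}]$ has coordinates
$t_{2i-1}=x_{ii}$ and $t_{2i}=-1/x_{ii}$. Hence
\[
\epsilon\,\omega_{w\mu}(\iota(x)[w^{-1}])=\prod_i(\chi_i\eta_{n+1-i})(x_{ii})\,|x_{ii}|^{-1}.
\]
By Tate's functional equation, $\gamma(0,\rho)\rho(t)|t|^{-1}$ tends to $\delta_0(t)$ as
$\rho\to1$. We conclude that $c=\prod_{i<j}a(\nu\chi_j/\chi_i)$.

\emph{Step 4: conclusion.} The operator $M(w_0)$ is its own transpose. So Lemma
\ref{rankone} gives $\Pp_{w_0\eta}M(w_0)=\prod_{i<j}a(\eta_j/\eta_i)\,\Pp_\eta$. At
$\eta=w_0\chi^{-1}$ this constant is $\prod_{i<j}a(\chi_j/\chi_i)$. Write
$f^\vee=M(w_0)f'$. By \eqref{rform}, the value that we seek is
\[
\Phi(0)\,(f,f^\vee)\prod_{i\ne j}\gamma(0,\chi_i/\chi_j)\prod_{i<j}a(\chi_j/\chi_i)\,a(\nu\chi_j/\chi_i).
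\]
Since $\gamma(s,\rho)\gamma(1-s,\rho^{-1})=\rho(-1)$, we have
\[
a(\rho)a(\nu\rho)=\big(\gamma(0,\rho)\gamma(0,\rho^{-1})\gamma(-1,\rho)\gamma(-1,\rho^{-1})\big)^{-1},
\]
and the proposition follows.
\end{proof}

\subsection{}
We also need the Fourier transform of $\omega_\chi$ on $V$. Computations of this type are
classical (see \cite{SF}).

\begin{lemm}\label{fourier}
Let $F=\R$, let $\chi$ be admissible, $f\in I(\chi)$ and $\Psi\in C_c^\infty(X)$. For $\Re(s)$
large,
\begin{multline*}
\prod_i\gamma(s,\chi_i)\int_X\widehat\Psi(x)\,\Pp_\chi f(x)\,|\det x|^{s+n-1}\dm x\\
=(-1)^{n(n-1)/2}\int_X\Psi(y)\,\Pp_\chi f(-y^{-1})\,|\det y|^{n-s}\dm y .
\end{multline*}
\end{lemm}

\begin{proof}
By analytic continuation in $\chi$, it suffices to prove the identity with $\omega_\chi$ in
place of $\Pp_\chi f$, for generic $\chi$ in the cone where $\omega_\chi$ is continuous. As
generalised functions of $-y^{-1}$, both sides then belong to $\Dd(\chi\nu^{s-n})$. By Lemma
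\ref{bruhat}, we may assume that $\Psi$ is supported in the set of $y=\diag(t_i')[u'^*]$ with
$u'\in U$.

For $x=\diag(t_i)[uu'^{-1}]$ we have
$\frac12\trd(xy)=\sum_it_it'_i+\sum_{i<j}t_it'_j\Nrd(u_{ij})$. The Fresnel integral
$\int_D\psi(t\,\Nrd\,b)\,db$ is $-|t|^{-2}$. Hence
\[
\int_U\widehat\Psi(\diag(t_i)[u])\,du=(-1)^{n(n-1)/2}\int_X\Psi(y)
\prod_i\psi(t_it'_i)\prod_{i<j}|t_it'_j|^{-2}\,dy .
\]
In the coordinates $x=\diag(t_i)[u]$ we have
$\dm x=\prod_i|t_i|^{2(n+1-2i)}\frac{dt_i}{|t_i|}\,du$. The remaining integral over $t_i$ is thus
taken against $\chi_i(t_i)|t_i|^{s-1}dt_i$. By Tate's functional equation, the left side of the
lemma is
\[
(-1)^{n(n-1)/2}\int_X\Psi(y)\prod_i\chi_i(-1/t'_i)\,|t'_i|^{2-2i-s}\,dy,
\]
which is the right side.
\end{proof}

\section{Proofs of Theorem \ref{MAIN2} and Corollary \ref{MAIN3}}\label{S7}

\subsection{}
In the situation of Theorem \ref{MAIN2}, $\chi$ is admissible and $\Pi_v\simeq I(\chi)$. It is
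enough to show that $\ell_v$ is a multiple of $\Pp_\chi$. Indeed, the same result for the
complex conjugate of $\Pi$ then shows that $f^\vee\mapsto\overline{\ell_v(f)}$ is a multiple of
$\Pp_{\chi^{-1}}$, and Proposition \ref{kappa} gives the formula for $\alpha_v$. For finite $v$
our claim follows from multiplicity one.

\subsection{}
Let $k=\Q$ and $v=\infty$. Write $\chi_i(t)=t^{\lambda_i}$ for $t>0$. Then
$\lambda_i-\lambda_j\notin\Z$ for $i\ne j$, so $\chi$ is generic. There are $2^n$ open orbits,
given by the signs of the $t_i$. By Lemma \ref{bruhat}, the $\omega_{\chi e}$ with
$e\in\{1,\sgn\}^n$ form a basis of $\Dd(\chi)$. Note that $I(\chi e)=I(\chi)$. Write
$\ell_\infty=\sum_ec_e\Pp_{\chi e}$. We have to show that $c_e=0$ for $e\ne1$.

For a Schwartz function $\Phi$ on $V(\A)$, consider
\[
\int_{[G]}\varphi(g)\sum_{\xi\in X(\Q)}\Phi(\xi[g])\,\nu(g)^{s+n-1}dg
=\int_{X(\A)}\Phi(x)P_\varphi(x)|\det x|^{s+n-1}\dm x .
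\]
The part where $\nu(g)\ge1$ is entire. To the other part we apply Poisson summation on
$V(\Q)$. The singular matrices contribute nothing. Indeed, the sum over those with a given
kernel is left invariant under the adelic unipotent radical of the stabiliser of that
kernel, and $\varphi$ is cuspidal and orthogonal to the constants. So the integral is entire,
and for $\Re(s)$ very negative it equals
$\int\widehat\Phi(-y)P_\varphi(-y^{-1})|\det y|^{n-s}\dm y$.

Take $S$ large, $\Phi_w=\widehat\Psi_w$ with $\Psi_w\in C_c^\infty(X(\Q_w))$ for $w\in S$, and
$\Phi_p=1_{V(\Z_p)}$ for $p\notin S$. By \eqref{ur1} and the functional equation of
$L^S(s,\tau)$, we obtain for $\Re(s)$ large
\begin{multline*}
\prod_{w\in S}\gamma(s,\tau_w,\psi_w)\int\widehat\Psi_w(x)\,\ell_w(\varphi_w)(x)\,|\det x|^{s+n-1}\dm x\\
=\prod_{w\in S}\int\Psi_w(y)\,\ell_w(\varphi_w)(-y^{-1})\,|\det y|^{n-s}\dm y .
\end{multline*}
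Fix data at the primes $p\in S$ for which the factors on the right are not identically zero.
The factors at $p$ on both sides are then non-zero convergent Laurent series in $p^{-s}$ with
finitely many negative powers. They have no zeros or poles for $\Re(s)$ large. We let the data
at $\infty$ vary and apply Lemma \ref{fourier} to each $\chi e$. As the $\Pp_{\chi e}$ are linearly
independent, we find that
\[
\prod_i\gamma(s,\chi_i)/\gamma(s,\chi_ie_i)
\]
has no zeros or poles for $\Re(s)$ large whenever $c_e\ne0$. If $e_i=\sgn$, the $i$th factor is
a constant times $\tan(\pi(s+\lambda_i)/2)^{\pm1}$, which has a zero or a pole exactly at the
points of $\Z-\lambda_i$. These sets are disjoint for distinct $i$. So $e=1$, and Theorem
\ref{MAIN2} is proved. \qed

\subsection{}
We turn to Corollary \ref{MAIN3}. As $\tau_\infty$ is a principal series, $\tau$ is not a transfer
from $G_{n/2}(\A)$. By \S\ref{prelimJL}, $\Pi$ is cuspidal and spherical at every place.

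Let $f\in I(\chi)$ and $f^\vee\in I(\chi^{-1})$ be the vectors at $\infty$ which are equal to $1$ on
the compact group $H_1(\R)$. Then $\Pp_\chi f(1)$, $\Pp_{\chi^{-1}}f^\vee(1)$ and $(f,f^\vee)$ are the
integrals over $P_0\backslash G$ of one and the same spherical function. We have
$\int_D(1+\Nrd\,b)^{-z-2}db=4\pi^2/(z(z+1))$. By the Gindikin--Karpelevich formula, the common
value is the product of these numbers over $z=2(j-i)$, $i<j$. Finally
$\gamma(s,1)=\Gamma_\R(1-s)/\Gamma_\R(s)$. Theorem \ref{MAIN2} now gives (1).

For (2), the exponents of all the $\tau_v$ are at most $\frac12-\frac1{n^2+1}$ in absolute value
\cite{LRS}. Hence $L^S(2,\tau,\Ad)\asymp1$, and Stirling's formula gives
$\alpha_\infty\asymp\prod_{i<j}|\lambda_i-\lambda_j|^3$. By \cite{Li}, we have
$L^S(1,\tau,\Ad)\ll\prod_{i<j}|\lambda_i-\lambda_j|^\varepsilon$.

Let $p\in S$. The parameter of $\tau_p$ lies in the compact set of unramified $\chi$ which satisfy
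the above bound and for which $\bar\chi$ is a permutation of $\chi^{-1}$. For such $\chi$ the
representation $I(\chi)$ is irreducible \cite{Ta}. If $f$ and $f^\vee$ are spherical, it follows
that $\Pp_\chi f\ne0$, and by multiplicity one $\Pp_{\chi^{-1}}f^\vee$ is a non-zero multiple of
$\overline{\Pp_\chi f}$. The expression for $\alpha_p(f,x_p)$ in Theorem \ref{MAIN2} is thus
non-zero for some $x_p$, and it is continuous in $\chi$. By compactness, there is a finite set of
points $x_p$ on which the maximum of $\alpha_p$ is bounded below independently of $\tau$.

Formula \eqref{mainformula} now gives
$|P_\varphi(x)|^2\gg\prod_{i<j}|\lambda_i-\lambda_j|^{3-\varepsilon}$ for some $x$ in a fixed finite
set with $x_\infty=1$. Each of these periods is a convex combination of the values of $\varphi$ at
finitely many fixed points. \qed

\section{Comparison with the Plancherel normalisation}\label{S8}

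\subsection{}
Let $v$ be a finite place where $B$, $\tau$ and $\psi$ are unramified, and let $\varphi_v$ be
spherical. Comparing \eqref{mainformula} for $S$ and $S\cup\{v\}$ gives
\[
\alpha_v(\varphi_v,1)=\frac{\vol(H_1(\Oo_v))}{\vol(X(\Oo_v))}\cdot
\frac{L(2,\tau_v\times\tau_v^\vee)}{L(1,\tau_v\times\tau_v^\vee)} .
\]
So the right side of \eqref{mainformula} is the regularised product of all the $\alpha_v$. With
respect to the probability Haar measure on unitary unramified $\chi$, the spherical Plancherel
densities of $X(k_v)$ (see \cite{HS}) and of $\GL_n(k_v)$ are
\[
\frac{\vol(H_1(\Oo_v))}{\vol(X(\Oo_v))}\frac{\zeta_v(2)^n}{n!}
\prod_{i\ne j}\frac{L(2,\chi_i/\chi_j)}{L(0,\chi_i/\chi_j)}
\qquad\text{and}\qquad
\frac{\zeta_v(1)^n}{n!}\prod_{i\ne j}\frac{L(1,\chi_i/\chi_j)}{L(0,\chi_i/\chi_j)},
\]
where $\GL_n(k_v)$ has the measure $|\det g|^{-n}\prod dg_{ij}$. Their quotient is
$\alpha_v(\varphi_v,1)$, as predicted in \S\ref{SVpred}.

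\subsection{}
Let $v$ be finite and $\tau_v$ square-integrable. Suppose that the functions $|\ell_v(\varphi)|$
are square-integrable on $X(k_v)/k_v^\times$; this holds for instance if $B_v$ is split \cite{LO2}.
In \eqref{schur}, take for $\Phi$ the characteristic function of the integral matrices, and
integrate first over $k_v^\times$ against $dt/|t|$. Since
$\gamma(s,1,\psi_v)\int_{\Oo_v}|t|^{ns-1}dt$ tends to $1/n$, dominated convergence gives
\[
|\kappa_v|\,\langle\varphi,\varphi\rangle_v=\frac{|\gamma(0,\tau_v,\Ad,\psi_v)|}{n}
\int_{X(k_v)/k_v^\times}|\ell_v(\varphi)|^2 .
\]
The fraction is the formal degree $d(\tau_v)$ \cite{HII}. Thus
$\int_{X(k_v)/k_v^\times}\alpha_v(\varphi,x)=1/d(\tau_v)$, which is the normalisation of
\S\ref{SVpred}.

\subsection{}
In the definite case, Harish-Chandra's spherical Plancherel densities of $G(\R)$ and $\GL_n(\R)$
are constant multiples of
\[
\prod_{i\ne j}\gamma(0,\chi_i/\chi_j)\gamma(-1,\chi_i/\chi_j)\qquad\text{and}\qquad
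\prod_{i\ne j}\gamma(0,\chi_i/\chi_j).
\]
Up to a constant, their quotient is the factor $\alpha_\infty$ of Corollary \ref{MAIN3}.

\end{document}
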